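# Uniqueness of travelling vortex pairs, from point vortices to the Sadovskii patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $\omega=\lambda(G\omega-Wy-\gamma)_+^q$ for a travelling vortex pair of the planar Euler equations has exactly one solution up to translation, for all $q\ge0$, $\lambda,W>0$ and $\gamma\ge0$. The case $q=0$ is that of vortex patches. No smallness, fore-aft symmetry or variational characterisation is assumed. In particular, the Sadovskii patch is unique, and the translating patch pairs form a single curve joining it to a pair of point vortices. Every patch on this curve is orbitally stable.

## 1. Introduction

Let $H=\{\xi=(x,y):y>0\}$ and
$$G\omega(\xi)=\int_H G(\xi,\xi')\omega(\xi')\,d\xi',\qquad G(\xi,\xi')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|\xi-\xi'|^2}\Big).$$
For $q\ge0$, $\lambda,W>0$ and $\gamma\ge0$, consider
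$$\omega=\lambda f_q(G\omega-Wy-\gamma),\qquad f_q(t)=\begin{cases}t^q,&t>0,\\0,&t\le0.\end{cases}\tag{1}$$
A *solution* is a nonzero $\omega\in L^1\cap L^\infty(H)$ satisfying (1). Its odd extension in $y$ is a vortex pair travelling with speed $W$. The case $q=\gamma=0$ is the Sadovskii patch, and $(q,\gamma)=(1,0)$ is the Lamb dipole.

We write $\psi=G\omega$ and $\Psi=\psi-Wy-\gamma$. Mass, impulse and energy are
$$m=\int_H\omega,\qquad I=\int_Hy\omega,\qquad E=\frac12\int_H\omega\psi .$$
Each solution has exactly one rescaling $\kappa_1\omega(\kappa_2\,\cdot)$ with $\lambda=W=1$, which we call *normalised*.

### Known results

Sadovskii [20] computed the touching patch in 1971 and doubted that its existence and uniqueness could be settled analytically. Computations of Deem–Zabusky [10] and Pierrehumbert [18] led to the conjecture that a curve of patch pairs joins it to two point vortices. Hmidi and Mateu [15] constructed the curve near the point vortices, and García and Haziot [13] continued it by global bifurcation.

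Sadovskii patches were constructed by Choi–Jeong–Sim [9] and, by a different method, by Huang–Tong [16]. Abe, Choi, Jeong, Sim and Woo [2] constructed energy maximisers with $\gamma=0$ for every $q$; see also [23]. The best results on uniqueness that I know of are the following.

- The Lamb dipole is unique (Burton [4]).
- Sufficiently concentrated patch pairs are unique (Cao–Qin–Zhan–Zou [7]).
- For $q=1$, maximisers are unique near the Lamb dipole and at large impulse (Abe–Jeong–Qin–Zhan [3]). The intermediate range is left open there.
- Sadovskii patches lying in an explicit narrow band are nondegenerate (del Pino–Musso–Wei [11], computer assisted).

Qin, Sim and Woo [19] proved that maximising Sadovskii patches are convex. They call the uniqueness of the Sadovskii patch "a central open question", and also ask whether the maximisers of [2] are unique [19, §1.5].

### New results

**Theorem 1.** *For all $q\ge0$, $\lambda,W>0$ and $\gamma\ge0$, equation (1) has exactly one solution up to translation in $x$. It has bounded support and, once centred, is even and nonincreasing in $|x|$. Its stream function depends continuously on the parameters in $C^1(\overline H)$. The linearised operator $-\Delta-\lambda f_q'(\Psi)$ on $\dot H^1_0(H)$ has Morse index one, and its kernel is spanned by $\psi_x$.*

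**Theorem 2.** *Fix $q\ge0$ and put $p=1+1/q\in(1,\infty]$. Along the normalised solutions, the scale-invariant quantity*
$$\Theta=\frac{m^{q+3}}{I^2\|\omega\|_p^{q+1}}$$
*is strictly monotone in $\gamma\in[0,\infty)$. If $q=1$, so is $I/m$.*

A *steady patch* is a nonempty bounded open set $\Omega\subset H$ such that $G1_\Omega-Wy$ equals a single constant $\gamma$ on $\partial\Omega$, for some real $W,\gamma$. No regularity or connectedness is required.

**Corollary 3.** *Up to translation and dilation, the steady patches form a single continuous curve $(\Omega_\gamma)_{\gamma\ge0}$. Only $\Omega_0$ touches the axis, so the Sadovskii patches of [2, 9, 11, 16] all coincide. Along the curve, $m^3/I^2$ decreases strictly to $0$. After rescaling, $\Omega_\gamma$ converges to a point vortex as $\gamma\to\infty$.*

**Corollary 4.** *Each of the following problems has a unique maximiser up to translation, for all $m_0,I_0,\lambda>0$ and $1<p\le\infty$:*

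1. *maximise $E$ over $\omega\ge0$ with $I\le I_0$ and $\|\omega\|_p\le1$;*
2. *maximise $E-\|\omega\|_2^2/(2\lambda)$ over $\omega\ge0$ with $I=I_0$ and $m\le m_0$;*
3. *maximise $E$ over $0\le\omega\le1$ with $I\le I_0$ and $m\le m_0$.*

*Every steady patch is a maximiser in (3).*

The stability theorems for sets of maximisers in [2], [1] and [5] therefore give orbital stability of each individual wave. As in those papers, the perturbed vorticity is odd in $y$ and nonnegative in $H$.

### Method

Cao, Guo, Peng and Yan [6] prove local uniqueness of concentrated patches in bounded domains as follows. A normalised difference of solutions converges to a solution of the linearised free boundary problem. Bilinear Pohozaev identities, which contain only line integrals, then force this limit to vanish. They evaluate the line integrals asymptotically.

We use their scheme without a small parameter. We write the identities on the boundary of a quadrant and determine the *signs* of the line integrals.

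The signs come from Courant's nodal theorem, as in Lin's work on least energy solutions [17]. That argument needs a second eigenfunction, and a general solution has no known Morse index. We overcome this by deforming the boundary condition on the symmetry line, which leaves the interior equation and hence the identities available.

Passing from nondegeneracy to uniqueness by continuation to an explicit case is a familiar strategy; compare Frank and Lenzmann [12].

## 2. The shape of a solution

Since $G\le y/(\pi|\xi-\xi'|)$, we have $\psi/y\to0$ at infinity, so solutions have bounded support. Also $\psi\in W^{2,r}_{\rm loc}(\overline H)$ for all $r<\infty$, and $\nabla^j\psi=O(|\xi|^{-1-j})$ at infinity. Put
$$Q=\{x>0,\ y>0\},\qquad P=-\Psi_x,\qquad Z=\Psi_y,\qquad z(x)=Z(x,0),\qquad z_0=z(0).$$
Write $f=f_q$ and $F(t)=t_+^{q+1}/(q+1)$. Let $\Phi=\lambda F(\Psi)$ for a solution, and $\Phi=\Psi1_\Omega$ for a steady patch $\omega=1_\Omega$. In both cases $\nabla\Phi=\omega\nabla\Psi$, and $\Phi=0$ on $\partial H$.

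**Lemma 5.** *Let $\omega$ be a solution or a steady patch. After a translation, $\omega$ is even and nonincreasing in $|x|$, and the following hold.*

*(a) $P\ge cxy$ on each bounded subset of $Q$, and $P=O(xy|\xi|^{-4})$ at infinity.*

*(b) The tensor $T=\nabla\Psi\otimes\nabla\Psi-(\frac12|\nabla\Psi|^2-\Phi)\mathrm{Id}$ is divergence free, and for every $x$,*
$$\int_0^\infty\big(\tfrac12\psi_y^2-\tfrac12\psi_x^2-\Phi\big)\,dy=0.\tag2$$

*(c) $W>0$, and $z$ decreases strictly on $[0,\infty)$ from $z_0>W$ to $-W$.*

The symmetry proof is an infinitesimal form of continuous Steiner symmetrisation as used in [8, 14]. For patches, the inequality $z_0>W$ is in [9].

*Proof.* For $t>0$ the set $\{\omega>t\}$ is open, and $\Psi$ is constant on its boundary. Let $\nu$ be Lebesgue measure on $\{(\xi,t):0<t<\omega(\xi)\}$. Let $e(\xi,t)$ be the midpoint of the component of $\{x':\omega(x',y)>t\}$ containing $x$.

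The function $\psi$ takes equal values at the two ends of each component, so $\int e\,\psi_x\,d\nu=0$. As $G_x$ is antisymmetric and $|G_x|\le C/|\xi-\xi'|$, this gives
$$\iint(e-e')\,G_x(\xi,\xi')\,d\nu\,d\nu'=0.$$

For fixed $y\ne y'$ we have $G=g(x-x')$, with $g$ even and $g'<0$ on $(0,\infty)$. If intervals $J,J'$ have midpoints differing by $d=e-e'$, then
$$\int_J\int_{J'}g'(x-x')\,dx'dx=\int_0^\infty g'(u)\,[j(u-d)-j(u+d)]\,du,$$
where $j$ is the convolution of the indicators of the two centred intervals. Since $j$ is even, compactly supported and nonincreasing in $|u|$, this integral has the strict sign of $-d$. Hence $e$ is constant $\nu$-almost everywhere, which is the symmetry claim.

Now $-\omega_x$ is a nonzero positive measure on $Q$, and
$$P(\xi)=\frac1{4\pi}\int_Q\log\Big(1+\frac{16xyx'y'}{|\xi-\xi'|^2|\xi+\xi'|^2}\Big)(-\omega_x)(d\xi').\tag3$$
This gives (a), and (a) shows that $z$ is strictly decreasing.

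Direct differentiation gives $\operatorname{div}T=0$, and $T$ differs from its limit at infinity by $O(|\xi|^{-2})$. Integrating the first row over $\{x'>x\}\cap H$ gives (2). Integrating the second over $H$ gives $\int_{\mathbb R}(z^2-W^2)\,dx=0$.

With $U=z+W=\psi_y(\cdot,0)>0$, the last identity reads $\int U^2=2W\int U$, so $W>0$. Finally, $z>-W$ everywhere and $z^2<W^2$ for large $x$, which forces $z_0>W$. ∎

From here through Section 6, solutions are normalised and even. We denote by $a$ the positive zero of $z$, and put $\Gamma=\{\Psi=0\}\cap H$.

On the open set where $(\Psi,\nabla\Psi)\ne0$, which contains $Q$, define the positive measure $V=f'(\Psi)$. For $q>0$ it has density $q\Psi^{q-1}1_{\{\Psi>0\}}$. For $q=0$ it is arclength on $\Gamma$ divided by $|\nabla\Psi|$. Then $\nabla\omega=V\nabla\Psi$ and $V\Psi=q\omega$. Consequently
$$-\Delta u=Vu\tag4$$
is satisfied by the generators of translation, rotation and scaling:
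$$P,\qquad Z,\qquad xZ+yP,\qquad S_0=(1-q)\,\xi\cdot\nabla\Psi-2\Psi .$$
Write $\mathcal E(u,u')=\int_Q\nabla u\cdot\nabla u'-\int_QVuu'$.

**Lemma 6.** *(a) On $\dot H_0^1(Q)$ we have $\mathcal E(u,u)\ge0$, with equality only for multiples of $P$.*

*(b) Let $u\in C(\overline Q)\cap H^1_{\rm loc}(Q)$ solve (4) in $Q$, and let $O\neq Q$ be a component of $\{u\ne0\}\cap Q$. Suppose that $\nabla u\in L^2(O)$ and that $u\to0$ at infinity in $O$. Then $u\ne0$ at some point of $\partial O\cap\partial Q$.*

*(c) A continuous $H^1_{\rm loc}$ solution of (4) in $Q$ that vanishes on a nonempty open set is zero.*

*Proof.* Testing the equation for $P$ with $u^2/P$ gives $\mathcal E(u,u)=\int_QP^2|\nabla(u/P)|^2$, first for test functions and then by density. This proves (a).

Suppose (b) fails, with $u>0$ in $O$. Then $(u-\varepsilon)_+1_O$ has compact support in $Q$. Test (4) with it and let $\varepsilon\to0$. This gives equality in (a) for $u1_O$, so $O=Q$, a contradiction.

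For (c), note that $\operatorname{div}(P^2\nabla(u/P))=0$. Planar divergence-form equations with locally bounded, locally uniformly positive coefficients have the unique continuation property [21, Ch. 16]. ∎

In the next two lemmas, functions of $y$ are evaluated at $(0,y)$. On this axis $Z'=P_x-f(\Psi)$.

**Lemma 7.** *There is $y_0>0$ such that $Z$ has the strict sign of $y_0-y$. Hence $\nabla\Psi\neq0$ on $\Gamma$, and $\{y:\Psi>0\}$ is an interval $(y_-,y_+)$. The function $P_x$ is positive, continuous and bounded. With $\rho=-Z/P_x$, the function $\rho-y$ is nondecreasing.*

*Proof.* We first show that $\beta=y+xZ/P$ extends continuously from $Q$ to the positive $y$-axis.

If $q>0$, then $\psi\in C^2(\overline H)$. If $q=0$, then $\psi$ is smooth off $\overline\Gamma$. Near a point of $\Gamma$ where $\nabla\Psi\ne0$, the curve $\Gamma$ is $C^{1,1/2}$. By classical potential theory, $D^2\psi$ is continuous up to $\Gamma$ from each side there, with jump $\pm n\otimes n$. On the axis the normal $n$ is vertical, so $\psi_{xx}$ is continuous at that point.

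In all these cases $P_x>0$ by Lemma 5(a), and $\beta\to y+Z/P_x$. At any remaining point of the axis we have $Z=0$, and $\beta\to y$ by Lemma 5(a). Thus $\beta-y$ always has the sign of $Z$.

Suppose that $\beta(0,y_1)<b<\beta(0,y_2)$ with $y_1<y_2$. The function
$$u=xZ+(y-b)P=(\beta-b)P$$
solves (4). It vanishes on the $y$-axis, equals $xz(x)$ on the $x$-axis, and is negative in $Q$ near infinity.

By Lemma 6(b), its positive component adjacent to $(0,y_2)$ contains an arc from $(0,y_2)$ to a point $(x_2,0)$ with $0<x_2<a$. The negative component adjacent to $(0,y_1)$ lies in the bounded region cut off by this arc. But $u\ge0$ on the boundary of that region, contradicting Lemma 6(b).

So $\beta$ is nonincreasing on the axis, and $\beta-y$ has at most one zero. It vanishes at the point $(0,y_0)$ where $\Psi$ attains its positive maximum. All the assertions follow; for boundedness of $P_x$, note that $\psi$ is $C^2$ near the origin. ∎

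Define
$$S=S_0-\frac{2\gamma}{z_0}Z .$$
This is an even solution of (4), with
$$S(x,0)=2\gamma\big(1-z(x)/z_0\big)\ge0,\qquad S=(1+q)y+O(1)\ \text{ at infinity}.\tag5$$

**Lemma 8.** *There is $s_*>y_0$ such that $S<0$ on $(0,s_*)$ and $S>0$ on $(s_*,\infty)$. On each of these intervals $Z/S$ is strictly increasing. Moreover $|S|\ge cy(s_*-y)$ on $(0,s_*)$.*

*Proof.* Let $D=(1+q)Z^2-2\Psi Z'$. It is continuous on $[0,\infty)$, with $D(0)=(1+q)z_0^2$, and
$$Z'S-ZS'=D.$$
We claim that $D>0$. Outside $(y_-,y_+)$ we have $\Psi Z'\le0$ and $Z\ne0$, so this is clear.

Inside $(y_-,y_+)$ everything is smooth and $\rho'\ge1$. From $Z=-\rho P_x$ and $Z'=P_x-\Psi^q$ we get $\rho P_x'=\Psi^q-(1+\rho')P_x$ and $D'=2qZP_x-2\Psi P_x'$. Therefore
$$\rho D'+2D=2Z^2+2\Psi^{q+1}+2\Psi P_x(\rho'-1)>0 .$$
Since $\rho$ has the sign of $y-y_0$, we get $D(y_0)>0$. At a first zero of $D$ on either side of $y_0$ we would have $\rho D'\le0$, which is impossible. This proves the claim.

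Thus $(S/Z)'=-D/Z^2<0$. So $S/Z$ decreases from $0$ on $(0,y_0)$. As $S(y_0)=-2\Psi(y_0)<0$, it decreases from $+\infty$ to $-\infty$ on $(y_0,\infty)$. This gives $s_*$, and shows that the zeros of $S$ at $0$ and $s_*$ are of first order. Finally, $(Z/S)'=D/S^2>0$. ∎

## 3. Compactness

**Proposition 9.** *For $(q,\gamma)$ in a bounded set, the solutions and their supports are uniformly bounded. If $(q_n,\gamma_n)\to(q,\gamma)$, any corresponding stream functions have a subsequence converging in $C^1(\overline H)$ to that of a solution for $(q,\gamma)$.*

*Proof.* Let $M=\max\Psi$ and $\ell=M^{(1-q)/2}$.

*Height.* On the axis, $(Z^2/2+F(\Psi))'=ZP_x<0$ for $y>y_0$. Hence $F(M)>1/2$, and so $M>1/2$.

Put $u(r)=\Psi(0,y_0\pm r)$. Since $-u''\le M^q$, we have $u\ge M/2$ for $r\le\ell$; in particular $y_0>\ell$. Lemma 7 gives $|Z|\ge rP_x$, so
$$(-ru')'=|Z|-rP_x+rf(u)\ge rf(u).$$
It follows that $-ru'\ge cM$ and $u\le M-cM\log(r/\ell)$ for $r\ge\ell$. Now $u=0$ at $y_+$, and $u=-\gamma\ge-CM$ at $y=0$. Therefore $y_+\le C\ell$.

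*Amplitude.* The vorticity is at most $M^q$ and is supported in $\{y\le y_+\}$. The formula $|\nabla G|=y'/(\pi|\xi-\xi'||\xi-\bar\xi'|)$, where $\bar\xi'=(x',-y')$, gives $|\nabla\psi|\le CM^q\ell=CM/\ell$. Since $\psi_y(0,y_0)=1$, a bound of the same form holds for $\nabla\Psi$.

So $\Psi\ge M/2$ on a disc of radius $c\ell$ about $(0,y_0)$. On that disc $G((0,y_+),\cdot)\ge c$. Hence
$$cM\le\psi(0,y_+)=y_++\gamma\le C\sqrt M .$$
Thus $M$ and $y_+$ are bounded. The Green representation now gives $\psi\le C$, $|\nabla\psi|\le C/(1+y)$, and a uniform $C^{1,1/2}$ bound.

*Width.* Suppose that $\Psi_n(x_n,y_n)>0$ with $x_n\to\infty$. The functions $x\mapsto\int_0^\infty\psi_ne^{-y}dy$ are uniformly bounded and nonincreasing on $(0,x_n)$. So there are subintervals, of length tending to infinity, on which their oscillation tends to zero. Translate to the midpoints and pass to a subsequence. The limit $\psi$ in $C^1_{\rm loc}(\overline H)$ is independent of $x$.

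At the midpoints $\psi_n(\cdot,y_n)>y_n$, and $y_n\le C$. So $\psi'\ge1$ somewhere. Also $\psi$ is bounded, and it is affine wherever $\Psi<0$. Hence $\Psi$ has a largest zero $y_*>0$, and $\psi'=0$ beyond it.

Lemma 5(b) passes to the limit. It gives $Z^2/2+F(\Psi)=1/2$, and then
$$0=\int_0^{y_*}\Big(\tfrac12(Z+1)^2-\tfrac12(1-Z^2)\Big)dy=\int_0^{y_*}Z^2\,dy+\gamma>0 .$$
This contradiction bounds the supports.

*Limits.* A weak-\* limit of the $\omega_n$ is even and nonincreasing in $|x|$. It is nonzero because $M_n>1/2$. By (3), the limiting set $\{\Psi=0\}$ is null. Hence $\omega_n\to f_q(\Psi)$ almost everywhere. ∎

## 4. Linearisation

This section justifies the linearisation, including at the corners of the Sadovskii patch.

Fix a solution and a box $K=[-R,R]\times[0,R]$ such that $\psi\le y/2$ outside the interior of $K$. Let
$$X=\{\sqrt y\,u:\ u\in C(K)\text{ even in }x\},\qquad\|\varphi\|_X=\sup|\varphi|/\sqrt y .$$
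Densities on $K$ are extended by zero. Let $f^+$ be the upper semicontinuous envelope of $f$. On $K$ put
$$g_\varepsilon=\varepsilon^{-1}\big[f^+(\Psi+\varepsilon\sqrt y)-f(\Psi-\varepsilon\sqrt y)\big].$$

**Lemma 10.** *For every $\theta>0$ there are $\delta,C>0$ such that, for all small $\varepsilon$, the measure $g_\varepsilon$ is a sum of nonnegative measures $g^1+g^2+g^3$ with*
$$\operatorname{supp}g^1\subset\{y\ge\delta\},\quad g^1(B_r)\le Cr,\qquad g^2\le Cy^{-1/2},\qquad g^3(\mathbb R\times dy)\le\theta y^{-1/2}dy .\tag6$$
*Here $B_r$ is any disc of radius $r$.*

*Proof.* Near a point of $\Gamma$, use $t=\Psi$ as one of two $C^1$ coordinates. The functions $\varepsilon^{-1}[f^+(t+C\varepsilon)-f(t-C\varepsilon)]$ are bounded in $L^1_{\rm loc}(dt)$. This gives the bound on $g^1=g_\varepsilon1_{\{y\ge\delta\}}$, for any $\delta>0$.

If $q\ge1$ or $\gamma>0$, then $g_\varepsilon$ is bounded near $y=0$, and we take $g^3=0$.

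Let $q<1$ and $\gamma=0$. The function $v=\Psi/y$ is continuous on $K$, with $v(x,0)=z(x)$. With $s=\varepsilon/\sqrt y$,
$$g_\varepsilon=y^{q-1/2}\,\frac{f^+(v+s)-f(v-s)}{s}.$$
The quotient is bounded, uniformly in $s>0$, where $c\le|v|\le C$. This gives $g^2$ on a thin strip $\{y<\delta\}$, away from small boxes at $(\pm a,0)$.

The integral of the quotient over $|v|\le C$ is also bounded uniformly in $s$. So in the boxes
$$\int g_\varepsilon\,dx\le Cy^{-1/2}\sup\big(y^q/|v_x|\big),\qquad|v_x|=|P|/y\ge c .$$
If $q>0$, the supremum tends to zero as the boxes shrink. If $q=0$, we must show that $P/y\to\infty$ at $(a,0)$. We have
$$yv(a,y)=\int\big[G((a,y),\xi')-yG_y((a,0),\xi')\big]\omega(\xi')\,d\xi' .$$
Let $d=|\xi'-(a,0)|$. The region $d<2y$ contributes $O(y^2)$. Elsewhere the bracket is $O(y^3/d^3)$, because $G$ is odd in $y$. Thus $|v(a,y)|\le Cy$.

Since $-v_x\ge c$, the curve $\Gamma$ is locally a graph $x=l(y)$ with $|l(y)-a|\le Cy$. The measure $-\omega_x$ is $dy$ on this graph. Fatou's lemma in (3) now gives
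$$\liminf_{\xi\to(a,0)}\frac Py\ge c\int_0^c\frac{y'\,dy'}{(l(y')-a)^2+y'^2}=\infty .\qquad∎$$

**Lemma 11.** *The measure $\sqrt y\,V$ also has decompositions satisfying (6), and $A\varphi=G(V\varphi)$ is a compact operator on $X$. Suppose that $\varepsilon_n\downarrow0$, $\|\varphi_n\|_X\le1$, and that $\omega_n$ is even with*
$$f(\Psi+\varepsilon_n\varphi_n)\le\omega_n\le f^+(\Psi+\varepsilon_n\varphi_n)\quad\text{on }K .$$
*Then $G(\omega_n-\omega)/\varepsilon_n$ is precompact in $X$. If also $\varphi_n\to\varphi$ in $X$, then $(\omega_n-\omega)/\varepsilon_n\rightharpoonup V\varphi$ locally in $H$, and $G(\omega_n-\omega)/\varepsilon_n\to A\varphi$.*

*Proof.* In the coordinates just used, $\varepsilon^{-1}[f(t+\varepsilon b)-f(t)]\rightharpoonup b\,df(t)$ for each constant $b$. On a small disc, $\varphi_n$ lies between two constants close to the values of $\varphi$. Monotonicity of $f$ then gives the local weak convergence. In particular $g_\varepsilon\rightharpoonup2\sqrt y\,V$, so (6) passes to $\sqrt y\,V$.

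Potentials of signed measures dominated by $g^1$ or $g^2$ are bounded in $C^{2/3}(\overline H)$. For $g^1$ this follows from $g^1(B_r)\le Cr$, and for $g^2$ from $y^{-1/2}\in L^{3/2}(K)$. These potentials vanish at $y=0$, so they form a precompact subset of $X$. For the third part,
$$Gg^3(\xi)\le\frac\theta{2\pi}\int_0^\infty\log\frac{y+y'}{|y-y'|}\,\frac{dy'}{\sqrt{y'}}=C_0\theta\sqrt y,\tag7$$
with $C_0$ absolute. Since $\theta$ is arbitrary and $|\omega_n-\omega|\le\varepsilon_ng_{\varepsilon_n}$, both compactness claims follow.

To identify the limit, pair with a test function $\zeta$. We have $|G\zeta|\le Cy$, and (6) shows that $\int_{\{y<\delta'\}}yg_\varepsilon\to0$ as $\delta'\to0$, uniformly in $\varepsilon$. So local weak convergence suffices. ∎

Let $\mathcal H=\dot H^1_0(H)$, with quasi-continuous representatives.

**Lemma 12.** *The embedding $\mathcal H\subset L^2(V)$ is compact, so $A$ is compact, self-adjoint and nonnegative on $\mathcal H$. If $0\le u\in\mathcal H$ and $-\Delta u\le Vu$, then $u\le C\sqrt y$.*

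*Proof.* Write $V=V_1+V_2+V_3$ and $A=A_1+A_2+A_3$ according to (6). The embedding into $L^2(V_1)$ is compact by the trace theorem for measures of linear growth [22]. As $V_2\le C/y$ has bounded support, the embedding into $L^2(V_2)$ is compact by the Hardy inequality and Rellich's theorem. Hardy's inequality also gives
$$\int V_3u^2\le\theta\int_0^\infty\sup_xu^2\,\frac{dy}y\le\theta\int_H\frac{|u||u_x|}y\le2\theta\int_H|\nabla u|^2 .$$
Compactness follows.

For the second claim, the weak maximum principle gives $u\le Au$. We have $A_1u\le C\sqrt y$ by Cauchy–Schwarz in $L^2(V_1)$. We have $A_2u\le C\sqrt y$ because $V_2u\in L^2(K)$. Thus $u\le C\sqrt y+A_3u$.

For small $\theta$, we have $\|A_3\|_{\mathcal H\to\mathcal H}\le\frac12$, and $A_3\sqrt y\le\frac12\sqrt y$ by (7). Iteration gives $u\le2C\sqrt y$. ∎

## 5. Every solution is nondegenerate and has index one

**Proposition 13.** *On the even part of $\mathcal H$, the eigenvalues $\mu_1\ge\mu_2\ge\cdots$ of $A$ satisfy $\mu_1>1>\mu_2$. On the odd part, the largest eigenvalue is $1$, with eigenspace $\mathbb RP$.*

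The odd statement is Lemma 6(a). Identify even functions with their restrictions to $Q$. The restriction of $P$ has Rayleigh quotient one. It is not an even eigenfunction, since
$$\mathcal E(P,u)=-\int_0^\infty uP_x\,dy .\tag8$$
Here and below, integrals in $dy$ are along the $y$-axis. Hence $\mu_1>1$. The rest of this section proves that $\mu_2<1$.

### Step 1. Deforming the boundary condition

For $s\in[s_*,\infty]$, let $\mathcal H_s$ consist of the even functions in $\mathcal H$ that vanish on the *slit* $\{0\}\times[s,\infty)$. Call $\{0\}\times(0,s)$ the *window*. Put
$$k=P_x/|S|\quad\text{on }(0,s_*).$$
Let $\mu_j(s,\sigma)$ be the min-max values, in decreasing order, of
$$\frac{\int_QVu^2}{\int_Q|\nabla u|^2+\sigma\int_0^sku^2\,dy}\quad\text{on }\mathcal H_s .$$
We follow the path on which first $\sigma=0$ and $s$ decreases from $\infty$ to $s_*$, and then $s=s_*$ and $\sigma$ increases to $\infty$.

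The values $\mu_j$ are continuous on the first part of the path. Indeed, $\bigcap_{s'>s}\mathcal H_{s'}=\mathcal H_s$. Also $\bigcup_{s'<s}\mathcal H_{s'}$ is dense in $\mathcal H_s$, by dilation, or by truncation if $s=\infty$. So the orthogonal projections are strongly continuous, and the compressions of the compact operator $A$ are norm continuous.

They are continuous on the second part too. Lemma 8 gives $k\le C/y+C/(s_*-y)$. Integrating along circular arcs centred at the origin and at $(0,s_*)$ gives $\int ku^2dy\le C\int_Q|\nabla u|^2$ on $\mathcal H_{s_*}$.

For large $\sigma$ we have $\mu_2<1$. Otherwise, along a sequence $\sigma\to\infty$, there are $u_\sigma$ with denominator at most one, $\int_QVu_\sigma^2=1$ and $\int_QVu_\sigma P=0$. A weak limit lies in $\dot H^1_0(Q)$ and contradicts Lemma 6(a).

Suppose now that $\mu_2(\infty,0)\ge1$. Then $\mu_2(s,\sigma)=1$ somewhere on the path. Let $w$ be a corresponding second eigenfunction:
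$$\mathcal E(w,u)+\sigma\int_0^skwu\,dy=0\qquad(u\in\mathcal H_s).\tag9$$
We will show that $w=0$, which is a contradiction.

### Step 2. Regularity

Let $\Lambda$ be the Dirichlet part of $\partial Q$. We order it by running along the $x$-axis from $0$ to $\infty$ and then, if $s<\infty$, down the slit to its tip $(0,s)$. Let $N$ be the finite set consisting of the origin, $(a,0)$, $(0,y_\pm)$ and the tip.

Test (9) with $uw/(w^2+\varepsilon^2)^{1/2}$, where $u\ge0$. This shows that $-\Delta|w|\le V|w|$ in $H$. By Lemma 12, $|w|\le C\sqrt y$.

The measure $V$ satisfies $V(B_r)\le Cr$ locally in $H$. So does the Robin term, away from the tip. Reflection in the $y$-axis therefore shows that $w$ is continuous on $\overline Q$, except possibly at the tip.

Near the tip, $|w|-A|w|$ is subharmonic and $A|w|\in C^{2/3}$. Use polar coordinates there in which the slit is $\vartheta=\pm\pi$. Comparison with $r^{1/4}\cos(\vartheta/4)$ gives $|w|\le Cr^{1/4}$. Hence
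$$w\in C(\overline Q),\qquad\int_QV|w|+\sigma\int_0^sk|w|\,dy<\infty .$$

Near a point of $\Lambda\setminus N$, either $V$ is bounded, or $q>0$ and $V\le Cy^{q-1}$. So $Vw\in L^r$ there for some $r>2$. Thus $w$ is $W^{2,r}$, hence $C^1$, up to $\Lambda\setminus N$. The same holds for $P$. With $n$ the inner normal, define on $\Lambda\setminus N$
$$d\tau=\partial_nP\;d(\text{arclength}),\qquad\eta=\frac{\partial_nw}{\partial_nP}.$$
The measure $\tau$ is finite and has positive density. On the $x$-axis, $d\tau=-dz$.

Near infinity, $w$ is harmonic and has finite energy. If $s=\infty$, then
$$w=\alpha y/|\xi|^2+O(|\xi|^{-3})$$
for some constant $\alpha$. If $s<\infty$, then $w=O(|\xi|^{-2})$, and we set $\alpha=0$. These expansions may be differentiated.

### Step 3. The nodal structure

The first eigenfunction can be taken positive, so $w$ changes sign. It has exactly two nodal domains, by Courant's argument. If there were three, some nonzero combination of the restrictions of $w$ to two of them would be orthogonal to the first eigenfunction. It would have Rayleigh quotient one and so solve (9), contradicting Lemma 6(c).

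By Lemma 6(b), $w$ takes both signs on the window. After replacing $w$ by $-w$ if necessary, we claim that one of the following holds.

**(I)** $\eta\ge0$, and $w>0$ in $Q$ near infinity.

**(II)** There is $h\in(0,s)$ with $(h-y)\,w(0,y)\ge0$ on the window, and $\eta$ is nonincreasing along $\Lambda$.

Suppose first that $w$ has signs $+,-,+$ at three successive points of the window. Join the outer two by an arc in $\{w>0\}$. This arc encloses the connected set $\{w<0\}$. Outside the arc, $w$ is nonnegative and superharmonic, hence positive. This is (I).

If there is no alternating triple, then $h$ exists. Suppose that $\xi_1$ precedes $\xi_2$ on $\Lambda\setminus N$ and $\eta(\xi_1)<t<\eta(\xi_2)$. The solution $w-tP$ is negative along the inner normal at $\xi_1$ and positive along the inner normal at $\xi_2$. It equals $w$ on $\partial Q$.

By Lemma 6(b), an arc in $\{w<tP\}$ joins $\xi_1$ to a window point above $h$. Likewise an arc in $\{w>tP\}$ joins $\xi_2$ to a window point below $h$. The endpoints of these two disjoint arcs interlace on $\partial Q\cup\{\infty\}$, which is impossible. This proves (II).

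### Step 4. The Pohozaev identities

We claim that
$$\int_0^swP_x\,dy=0,\tag{10}$$
$$\int_\Lambda\eta Z\,d\tau+\sigma\int_0^s\frac Z{|S|}\,wP_x\,dy=0,\tag{11}$$
$$\int_\Lambda\eta S\,d\tau+\frac\pi2(1+q)\alpha=0.\tag{12}$$
Identity (10) follows from (8) and from (9) with $u=P$.

For continuous $u\in H^1(Q)$ with compact support in $\overline Q\setminus N$, integration by parts gives
$$\mathcal E(w,u)+\sigma\int_0^skwu\,dy=-\int_\Lambda u\eta\,d\tau .\tag{13}$$
Take logarithmic cutoffs $\zeta_j$ that vanish near $N$, increase to $1$ off $N$, and satisfy $\|\nabla\zeta_j\|_2\to0$.

Apply (13) to $\zeta_j$ times a fixed bump function at a point of $N$. The left side stays bounded. By Step 3, $\eta$ is bounded above or below near that point. So $\eta$ is $\tau$-integrable there.

Now let $Y=Z$ or $Y=S$, and let $\zeta$ be a cutoff with compact support in $\overline Q\setminus N$. Since $Y$ is an even solution of (4), we have $\mathcal E(Y,\zeta w)=0$. Subtract this from (13) with $u=\zeta Y$:
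$$\int_Q\nabla\zeta\cdot(Y\nabla w-w\nabla Y)+\sigma\int_0^s\zeta kYw\,dy+\int_\Lambda\zeta Y\eta\,d\tau=0 .$$

Let $\zeta\to1$. The cutoffs at $N$ contribute nothing, because $Y$ and $w$ are locally bounded and locally in $H^1$. The cutoff at infinity contributes $-\lim_{r\to\infty}\int_{\{|\xi|=r\}\cap Q}(Yw_r-wY_r)$. This is $0$ for $Y=Z$, and $\frac\pi2(1+q)\alpha$ for $Y=S$ by (5).

Finally, $\sigma\int kSw\,dy=-\sigma\int wP_x\,dy=0$. This cancellation is the reason for the choice of $k$. Identities (11) and (12) follow.

### Step 5. The signs

By (5) and Lemma 8, $S\ge0$ on $\Lambda$.

**Case (I).** If $s=\infty$, then $\alpha>0$. If $s<\infty$, then $\eta S>0$ far up the slit, by Hopf's lemma. Both contradict (12).

**Case (II).** The function $Z/|S|$ is decreasing on $(0,s_*)$. If $\sigma>0$, subtract its value at $h$ and use (10). This shows that the second term of (11) is nonnegative. Hence
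$$\int_\Lambda\eta Z\,d\tau\le0 .\tag{14}$$

If $s=\infty$, the expansions of $w$ and $\psi$ give $\eta=\frac{\pi\alpha}{2I}x+O(1/x)$ as $x\to\infty$. Since $\eta$ is nonincreasing, $\alpha\le0$. So (12) gives
$$\int_\Lambda\eta S\,d\tau\ge0,\quad\text{with equality if }s<\infty .\tag{15}$$

On the $x$-axis, Lemma 5(c) gives
$$\int_0^xZ\,d\tau=\tfrac12\big(z_0^2-z(x)^2\big)>0\qquad(0<x\le\infty).\tag{16}$$

We now show that $\eta\equiv0$. Each set $\{\eta>t\}$ is an initial segment of $\Lambda$.

*Suppose that $\gamma=0$ and $s=\infty$.* Then $S=0$ on $\Lambda$, so $\alpha=0$ by (12). Thus $\eta$ decreases to zero. By (16) and the layer-cake formula, $\int\eta Z\,d\tau>0$ unless $\eta\equiv0$. So (14) gives $\eta\equiv0$.

*In all other cases* $\int_\Lambda S\,d\tau>0$. Choose $\kappa$ so that $Y=Z-\kappa S$ has $\int_\Lambda Y\,d\tau=0$. If $s=\infty$, then $\kappa>0$ by (16). Hence (14) and (15) always give
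$$\int_\Lambda\eta Y\,d\tau\le0 .$$
On the other hand, $Y$ has positive integral over every proper initial segment of $\Lambda$:

- If $\kappa\ge0$, then $Y$ is strictly decreasing along the $x$-axis by (5), and negative on the slit. So it changes sign exactly once, from $+$ to $-$.
- If $\kappa<0$, the partial integrals along the $x$-axis are positive by (16). Going down the slit, $Z/S$ decreases, so $Y=S(Z/S-\kappa)$ can change sign only from $+$ to $-$. The partial integral is positive at the start of the slit and zero at its end. It is therefore positive in between.

Since
$$\int_\Lambda\eta Y\,d\tau=\int_{\mathbb R}\Big(\int_{\{\eta>t\}}Y\,d\tau\Big)dt,$$
the function $\eta$ must be constant. Then $\alpha=0$, and (12) gives $\eta\equiv0$.

Thus $w$ has zero Cauchy data far out on the $x$-axis, where it is harmonic. It vanishes near infinity, and hence everywhere by Lemma 6(c). This contradiction proves Proposition 13. ∎

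## 6. Proof of Theorem 1

We have $X\subset L^2(V)$, and $A$ maps $L^2(V)$ into $\mathcal H$. So generalised eigenvectors of $A$ in $X$ with nonzero eigenvalue come from $\mathcal H$. Conversely, the first even eigenfunction lies in $X$, by Lemma 12 and the estimates in Lemma 11. Proposition 13 therefore shows that $\mathrm{Id}-A$ is invertible on $X$, with Leray–Schauder index $-1$.

For $q'>0$ and $\gamma'\ge0$, define the completely continuous map
$$\mathcal T_{q',\gamma'}(\varphi)=G\big[1_Kf_{q'}(\varphi-y-\gamma')\big]\quad\text{on }X .$$

**Lemma 14.** *Let $\psi$ belong to a solution for $(q,\gamma)$, where $q\ge0$. Let $\mathcal B$ be a sufficiently small ball in $X$ centred at $\psi$. Then $\mathcal B$ contains no other solution for $(q,\gamma)$ with support in $K$. For all $(q',\gamma')$ close enough to $(q,\gamma)$, with $q'>0$,*
$$\deg(\mathrm{Id}-\mathcal T_{q',\gamma'},\mathcal B,0)=-1,$$
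*and every fixed point in $\mathcal B$ comes from a solution of (1).*

*Proof.* We claim that there is no sufficiently small $\varphi\ne0$ satisfying
$$\varphi=tG(\omega'-\omega)+(1-t)A\varphi,\qquad f(\Psi+\varphi)\le\omega'\le f^+(\Psi+\varphi),\tag{17}$$
with $t\in[0,1]$ and $\omega'$ even. Otherwise take a sequence $\varphi_n\to0$. By Lemma 11, a subsequence of $\varphi_n/\|\varphi_n\|_X$ converges to a unit vector fixed by $A$. This is impossible. The case $t=1$ gives the first assertion.

Next, the homotopy
$$\varphi=t\big(\mathcal T_{q',\gamma'}(\psi+\varphi)-\psi\big)+(1-t)A\varphi$$
has no solution with $\psi+\varphi\in\partial\mathcal B$ when $(q',\gamma')$ is near $(q,\gamma)$. If it did along a sequence of parameters, the $\varphi$'s would subconverge in $X$ and the vorticities weak-\*. The limit would solve (17). So the degree is that of $\mathrm{Id}-A$.

A fixed point in $\mathcal B$ is the potential of a uniformly bounded density on $K$. By interpolation it is $C^1$-close to $\psi$. It is therefore nonzero, and at most $3y/4$ on $\partial K$. By the maximum principle the same bound holds outside $K$, so the cutoff $1_K$ has no effect. ∎

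Let $n(q,\gamma)$ be the number of even normalised solutions. Fix $(q,\gamma)$, allowing $q=0$. By Proposition 9, one box $K$ serves for all solutions with nearby parameters. Proposition 9 and Lemma 14 show that $n(q,\gamma)$ is finite.

Surround these solutions by disjoint balls as in Lemma 14. For nearby $(q',\gamma')$ with $q'>0$, all solutions lie in these balls, by Proposition 9. Each ball has degree $-1$. Each fixed point in it has index $-1$, by Lemma 14 applied at $(q',\gamma')$. So each ball contains exactly one solution, and $n(q',\gamma')=n(q,\gamma)$.

It follows that $n$ is constant on $\{q>0,\ \gamma\ge0\}$ and takes the same value when $q=0$.

Finally, $n(1,0)=1$ is the uniqueness of the Lamb dipole [4]. For completeness, here is the argument in our class. The function $v(x,Y)=\psi(x,|Y|)/|Y|$ on $\mathbb R\times\mathbb R^3$ is the Newtonian potential of $(v-1)_+$. The symmetry argument of Lemma 5 applies in every direction of $\mathbb R^4$, so $v$ is radially decreasing. Then $v-1$ is a first Dirichlet eigenfunction, with eigenvalue one, of the ball $\{v>1\}$. This fixes the radius, and $C^1$ matching fixes the amplitude.

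Hence $n\equiv1$. Continuous dependence follows from Proposition 9, and the spectral statement is Proposition 13. ∎

## 7. Proofs of Theorem 2 and the corollaries

### Proof of Theorem 2

Let $\gamma>0$. We first show that the normalised solution $\psi_\gamma$ is differentiable in $\gamma$.

Choose $\zeta\in X$ equal to $1$ near $\operatorname{supp}\omega$, and put $\varphi_h=\psi_{\gamma+h}-\psi_\gamma$. For small $h$ we have $\omega_{\gamma+h}=f(\Psi+\varphi_h-h\zeta)$. Divide $(\varphi_h,h)$ by $\|\varphi_h\|_X+|h|\|\zeta\|_X$. By Lemma 11 the quotients are precompact, and each limit $(\varphi,t)\neq0$ satisfies $\varphi=A(\varphi-t\zeta)$.

Since $\mathrm{Id}-A$ is invertible, $t\ne0$ and $\dot\psi=\varphi/t$ is uniquely determined. So $\partial_\gamma\psi=\dot\psi$, and $\partial_\gamma\omega=V(\dot\psi-1)$ weakly.

Consider the following three variations. When $q=0$ we omit the third, since then $\Psi=0$ in $L^2(V)$.

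| $u$ | $Vu$ | $u-Au$ |
|---|---|---|
| $u_1=\dot\psi-1$ | $\partial_\gamma\omega$ | $-1$ |
| $u_2=\xi\cdot\nabla\Psi$ | $\xi\cdot\nabla\omega$ | $2\Psi+y+2\gamma$ |
| $u_3=\Psi$ | $q\omega$ | $(1-q)\Psi-q(y+\gamma)$ |

The last column is a basis of $\operatorname{span}\{1,y,\Psi\}\subset L^2(V)$. So the $u_i$ are independent. Let $\mathcal U$ be their span.

By Proposition 13, the symmetric form $B(u,u')=\int Vu\,(u'-Au')$ on the even part of $L^2(V)$ is nondegenerate and has exactly one negative direction. The space $\mathcal U$ contains a negative vector. If $q\ge1$, the table gives $B(u_3,u_3)<0$. If $q<1$, then $S_0=(1-q)u_2-2u_3$ satisfies $S_0-AS_0=(1+q)y+2\gamma$, and
$$B(S_0,S_0)=-(1+q)(3-q)I-4\gamma m<0 .$$

The first variations of $m$, $I$ and $\|\omega\|_p^p$ along $u\in\mathcal U$ are
$$\int Vu,\qquad\int yVu,\qquad p\int\Psi Vu,$$
where the last is omitted if $q=0$. If they all vanish, then $u$ is $B$-orthogonal to $\mathcal U$, hence to itself and to a negative vector. But $B$ is positive definite on the orthogonal complement of a negative vector. So $u=0$.

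Thus these variations map $\mathcal U$ isomorphically onto $\mathbb R^3$, or onto $\mathbb R^2$ if $q=0$. In particular $d\Theta$ does not vanish on $\mathcal U$. It vanishes on the scaling directions $u_2,u_3$, so $\Theta'(\gamma)\ne0$. Since $\Theta$ is continuous on $[0,\infty)$, it is strictly monotone.

For $q=1$, the same argument with $\operatorname{span}\{u_1,u_3\}$ and $\operatorname{span}\{1,y\}$ gives $(I/m)'\ne0$. ∎

### Proof of Corollary 3

Let $\Omega$ be a steady patch. Lemma 5 gives symmetry and $W>0$. We check that $\gamma\ge0$.

If $\overline\Omega$ meets the axis $\{y=0\}$, then $\gamma=0$. Otherwise let $y_->0$ be its least height. By symmetry, $(0,y_-)\in\partial\Omega$. Below that point $Z'=P_x>0$, so $Z\ge z_0>0$. Hence $\gamma=\int_0^{y_-}Z\,dy>0$.

The maximum principle now gives $\Psi>0$ in $\Omega$ and $\Psi\le0$ outside it. So $1_\Omega$ solves (1) with $q=0$, and Theorem 1 gives the curve. The patch $\Omega_0$ touches the axis because $z_0>0$.

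Hmidi and Mateu [15] construct steady patches that depend continuously on a small $\varepsilon>0$ and are asymptotic to the disc of radius $\varepsilon$ about a fixed point of $H$. On these, $\Theta=m^3/I^2$ takes every sufficiently small positive value. By Theorem 2, $\Theta$ therefore decreases to $0$, and for large $\gamma$ the patch $\Omega_\gamma$ is a dilate of one of theirs. ∎

### Proof of Corollary 4

(1) By [2, Theorem 6.1], maximisers exist, saturate both constraints, and solve (1) with $q=1/(p-1)$ and $\gamma=0$. By Theorem 1 they are rescalings of a single function. The two constraints fix the rescaling.

(2) By [3, Theorems 1.1 and 1.2], maximisers exist and solve (1) with $q=1$ and the given $\lambda$. Moreover, either they are the translates of one Lamb dipole, or they all have $m=m_0$. In the second case, the scale-invariant number $\sqrt\lambda\,I/m$ determines the normalised solution, by Theorem 2. Then $\lambda$ and $m$ fix the rescaling.

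(3) Maximisers exist by [9]. Since $E$ is convex, a maximiser $\omega$ also maximises $\omega'\mapsto\int\psi\omega'$ over the same set. So there are Lagrange multipliers $W,\gamma\ge0$ such that $\omega=1$ where $\Psi>0$, $\omega=0$ where $\Psi<0$, and
$$W(I-I_0)=\gamma(m-m_0)=0 .$$
Also $\omega=-\Delta\Psi=0$ almost everywhere on $\{\Psi=0\}$. The multipliers are not both zero, because $\omega$ is integrable. Both $\psi$ and $\psi/y$ tend to zero at infinity, so $\{\Psi>0\}$ is bounded and is a steady patch. Lemma 5 gives $W>0$, and hence $I=I_0$.

Thus either $\gamma=0$ and $m\le m_0$, or $\gamma>0$ and $m=m_0$. Since $\Theta$ is strictly decreasing, in both cases
$$m^3/I^2=\min\{\Theta(0),\,m_0^3/I_0^2\}.$$
This determines the patch. If $m_0$ and $I_0$ are the mass and impulse of a given steady patch, the maximiser is that patch. ∎

For the stability of patches we use Burton's theorem [5]. It concerns the maximisers of $E$, at given impulse, over the weak closure of the rearrangements of a nonnegative compactly supported vorticity in $L^r$, $r>2$. It states that this set is orbitally stable if it is nonempty and consists of rearrangements. For a steady patch $\Omega$, the weak closure is $\{0\le\omega\le1,\ m\le|\Omega|\}$. By Corollary 4(3), the maximisers are exactly the translates of $1_\Omega$. So every steady patch is orbitally stable.

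## References

1. K. Abe, K. Choi, Stability of Lamb dipoles, *Arch. Ration. Mech. Anal.* 244 (2022).
2. K. Abe, K. Choi, I.-J. Jeong, Y.-J. Sim, K. Woo, Existence and stability of Sadovskii vortices: from patch to smooth vortices, arXiv:2507.00910.
3. K. Abe, I.-J. Jeong, G. Qin, W. Zhan, A variational family of traveling vortex dipoles: transition, uniqueness, and stability, arXiv:2609.17962.
4. G. R. Burton, Uniqueness for the circular vortex-pair in a uniform flow, *Proc. R. Soc. Lond. A* 452 (1996).
5. G. R. Burton, Compactness and stability for planar vortex-pairs with prescribed impulse, *J. Differential Equations* 270 (2021).
6. D. Cao, Y. Guo, S. Peng, S. Yan, Uniqueness of planar vortex patch in incompressible steady flow, arXiv preprint, March 2017.
7. D. Cao, G. Qin, W. Zhan, C. Zou, Uniqueness and stability of traveling vortex pairs for the incompressible Euler equation, *Ann. PDE* (2025).
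8. J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics, *Invent. Math.* 218 (2019).
9. K. Choi, I.-J. Jeong, Y.-J. Sim, On existence of Sadovskii vortex patch, *Ann. PDE* (2025), arXiv:2406.11379.
10. G. S. Deem, N. J. Zabusky, Vortex waves: stationary "V states", interactions, recurrence, and breaking, *Phys. Rev. Lett.* 40 (1978).
11. M. del Pino, M. Musso, J. Wei, Nondegeneracy of the Sadovskii vortex, arXiv:2609.13362.
12. R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$, *Acta Math.* 210 (2013).
13. C. García, S. V. Haziot, Global bifurcation for corotating and counter-rotating vortex pairs, arXiv:2204.11327.
14. J. Gómez-Serrano, J. Park, J. Shi, Y. Yao, Symmetry in stationary and uniformly rotating solutions of active scalar equations, *Duke Math. J.* 170 (2021).
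15. T. Hmidi, J. Mateu, Existence of corotating and counter-rotating vortex pairs for active scalar equations, *Comm. Math. Phys.* 350 (2017).
16. D. Huang, J. Tong, Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation, arXiv:2406.09849.
17. C.-S. Lin, Uniqueness of least energy solutions to a semilinear elliptic equation in $\mathbb R^2$, *Manuscripta Math.* 84 (1994).
18. R. T. Pierrehumbert, A family of steady, translating vortex pairs with distributed vorticity, *J. Fluid Mech.* 99 (1980).
19. G. Qin, Y.-J. Sim, K. Woo, Geometric rigidity of variational Sadovskii vortices, arXiv:2612.16260.
20. V. S. Sadovskii, Vortex regions in a potential stream with a jump of Bernoulli's constant at the boundary, *J. Appl. Math. Mech.* 35 (1971).
21. K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
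22. V. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011.
23. *A new variational approach to the Sadovskii vortices*, arXiv:2612.16441.
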